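\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{application}[theorem]{Application}
\newtheorem*{thmmain}{Theorem \ref{Ttame}/\ref{Tproduct}}
\newtheorem*{coradelic}{Corollary \ref{Cadelic}}
\newtheorem*{cornewton}{Corollary \ref{Cnewton}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\be}{\mathbf e}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\pit}{\pi_1^{\mathrm{tame}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
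\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Tame monodromy of the hyperelliptic $p$-rank strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cH_g^f$ be the stratum of curves of $p$-rank $f$ in the moduli space
$\cH_g$ of hyperelliptic curves of genus $g\ge2$ in characteristic $p\ge3$.
We prove that, unless $(g,f)=(2,0)$, the preimage of $\cH_g^f$ in every connected
tame cover of $\cH_g$ is irreducible, and the fundamental group of $\cH_g^f$
surjects onto $\pit(\cH_g)\times\GL_f(\Z_p)$. The statement is false for
$(g,f)=(2,0)$, and it is false for wild covers when $f<g$.
It determines the joint monodromy of the stratum on all Tate modules of the Jacobian,
with no exceptional primes, and its monodromy on all covers of the curve with Galois
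group of order prime to $p$. We give applications to endomorphism rings, Newton
polygons, Hurwitz spaces and polynomials over finite fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge3$, and let
$\cH_g$ be the moduli stack over $k$ of smooth hyperelliptic curves of genus $g\ge2$.
A curve has $p$-rank $f$ if its Jacobian has $p^f$ geometric points killed by $p$.
The curves of $p$-rank $f$ form a reduced locally closed substack $\cH_g^f$, of
codimension $g-f$. This paper determines how much of the monodromy of $\cH_g$
survives on $\cH_g^f$.

Achter and Pries \cite[Thms.\ 5.2 and 5.7]{AP09} proved that every component of
$\cH_g^f$ has $\ell$-adic monodromy group $\Sp_{2g}(\Z_\ell)$ in two situations:
when $f\ge1$ and $\ell\ne p$ is odd; and when $f=0$, $g\ge4$ and $\ell$ avoids an
unspecified finite set depending on $p$. Their theorem says nothing about $\ell=2$,
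the remaining primes when $f=0$, the stratum $\cH_3^0$, or covers of $\cH_g$ that do not
come from torsion points of the Jacobian. We treat all of these at once.

Call a finite \'etale cover of $\cH_g$ \emph{tame} if it is tamely ramified along the
boundary of the space $\ov\cH_g$ of stable hyperelliptic curves, and let $\pit(\cH_g)$
be the group that classifies these covers. The $p$-adic Tate module of the Jacobian
gives a representation $\pi_1(\cH_g^f)\to\GL_f(\Z_p)$. Here is the main result.

\begin{thmmain}
Suppose $p$ is odd, $g\ge2$, $0\le f\le g$ and $(g,f)\ne(2,0)$.
\begin{enumerate}
\item[(i)] The preimage of $\cH_g^f$ in any connected tame cover of $\cH_g$ is irreducible.
\item[(ii)] For every nonempty open substack $U\subset\cH_g^f$, the homomorphism
\[
\pi_1(U)\longrightarrow\pit(\cH_g)\times\GL_f(\Z_p)
\]
is surjective.
\end{enumerate}
\end{thmmain}

Neither the exception $(2,0)$ nor the word ``tame'' can be removed
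(Remark \ref{Rsharp}). Prime-to-$p$ level structures define tame covers, and this gives
the complete form of the theorem of Achter and Pries.

\begin{coradelic}
Under the same hypotheses, the monodromy group of $\cH_g^f$ on the product of the Tate
modules at all primes is
\[
\Gamma_2\times\prod_{\ell\ne2,p}\Sp_{2g}(\Z_\ell)\times\GL_f(\Z_p),
\]
where $\Gamma_2\subset\Sp_{2g}(\Z_2)$ is the preimage of
$\Sym(2g+2)\subset\Sp_{2g}(\Z/2)$. The geometric generic Jacobian of $\cH_g^f$ has
endomorphism ring $\Z$.
\end{coradelic}

For $(g,f)=(3,0)$, this rules out the real multiplication left open in
\cite[Lemma 4.1 and Remark 4.2]{AP09}.

For $f=g$, the $\ell$-adic monodromy is due to J.-K.\ Yu (unpublished); see
\cite{AP07,Hal08}. For the non-supersingular strata of the moduli space $\cA_g$ of
principally polarized abelian varieties, it was found by Chai \cite{Cha05} using Hecke
correspondences, which do not preserve the hyperelliptic locus. The $p$-rank strata of
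$\mathcal M_g$ are treated in \cite{AP08}, and Luo and Watanabe \cite{LW26} recently proved
that the monodromy of any divisor in $\mathcal M_g$, $g\ge3$, is Zariski dense.
All of these results concern the action on Tate modules.

The argument in \cite{AP09} is an induction on the genus inside the symplectic group.
It does not extend directly to covers that ramify along the boundary, because the strata
are singular there and may split into several branches in such a cover. We use the
degeneration theorem of \cite{AP09}, and then study these branches.
First, near a tree of supersingular elliptic curves, the $p$-rank zero locus is governed by
a cone of symmetric matrices that are nilpotent as $p$-linear maps. For a suitable
tree with one fork, this cone stays irreducible in every Kummer cover.
Second, in any tame cover, the one-dimensional boundary strata of the $p$-rank zero
locus form a connected curve, and this curve lies on every component of that locus.
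In genus three there is no tree with a fork, and an argument with braid relations
takes its place.

The plan of combining a connected curve with a local study at superspecial points is
modelled on the work of Ekedahl and Oort on $\cA_g$ \cite{Oor01}. Oort studied the
hyperelliptic locus of genus three near products of supersingular elliptic curves in
\cite{Oor91}. Our parametrization of the cone is a Frobenius-twisted form of the
classical description of Jacobi matrices by Hankel determinants.

The local calculation also gives the generic Newton polygon. This extends the case $g-f=3$
\cite{Oor91,AP14} and strengthens \cite[Cor.\ 3.16]{AP09}, which says that the generic
curve of $p$-rank zero is not supersingular.

\begin{cornewton}
Suppose $p$ is odd and $r=g-f\ge3$. The generic curve of $\cH_g^f$ has $a$-number $1$, and its
Newton slopes are $0,\ 1/r,\ (r-1)/r,\ 1$, with multiplicities $f,\ r,\ r,\ f$.
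\end{cornewton}

\paragraph{\bf Applications:} Under the hypotheses of the main theorem:
\begin{enumerate}
\item[(i)] each connected Hurwitz space of covers of hyperelliptic curves, with Galois group of
order prime to $p$, has an irreducible $p$-rank $f$ stratum (Application \ref{Ahurwitz});
\item[(ii)] over a large finite field, prescribing the $p$-rank of $y^2=F(x)$ does not
affect the limiting distribution of the factorization type of $F$ (Application \ref{Afactor}).
\end{enumerate}

Section \ref{Sback} fixes notation and recalls the results we use.
Section \ref{Slocal} contains the local calculations, and Section \ref{Sbound}
studies the boundary of the $p$-rank zero stratum in a tame cover.
The main theorem and its consequences are proved in Section \ref{Smono}.

\section{Background}\label{Sback}

For a vector $x$, write $x^{(p^j)}$ for the vector of $p^j$-th powers of its coordinates.
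Put $[h]=1+p+\dots+p^{h-1}$ and $n=2g+2$. The letter $m$ denotes a positive integer prime to $p$.
A \emph{branch} is an irreducible component of a closed subset of the spectrum of a
complete local ring.

\subsection{Moduli spaces and stratifications}

Let $\cH_g^c\subset\ov\cH_g$ be the locus of curves of compact type. Such a curve $C$ is a
tree of curves of positive genus, joined at fixed points of the hyperelliptic involution.
Its universal deformation ring $R=R_C$ in $\ov\cH_g$ is a power series ring in the moduli
of the components and one smoothing parameter $s_e$ for each node $e$. Put
\[
R[m]=R[r_e]_e,\qquad r_e^m=s_e.
\]
The space of stable hyperelliptic curves with labeled branch points has coarse space
$\ov M=\ov M_{0,n}$. Let $M\subset M^c\subset \ov M$ be the loci of smooth curves and of curves of
compact type. The $s_e^2$ are local equations for the boundary of $M^c$.

If $Y$ maps to one of these spaces, $Y^f$ and $Y^{\le f}$ denote the loci of $p$-rank $f$ and of
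$p$-rank at most $f$. A stable curve of $p$-rank zero has compact type. We use the following facts.
\begin{enumerate}
\item[(A)] $\ov\cH_g^{\le f}$ is pure of dimension $g-1+f$, and $\cH_g^f$ is dense in it
\cite[Thm.\ 1]{GP05}, \cite[Lemma 3.2]{AP09}.
\item[(B)] The closure of each component of $\cH_g^f$ contains a tree of elliptic curves of
$p$-rank $f$, and it contains a component of $\cH_g^0$ \cite[Thm.\ 3.11(c), Cor.\ 3.15]{AP09}.
\item[(C)] Let $A$ be a principally polarized abelian variety of $p$-rank $0$ and $a$-number $1$
over an algebraically closed field. There are a basis $\omega_1,\dots,\omega_g$ of
$H^0(A,\Omega^1)$ and coordinates $t_{ij}=t_{ji}$ on the deformation space of $A$ with the
following properties \cite[\S\S2--3]{Oor00}. The Kodaira--Spencer isomorphism takes $dt_{ij}$
to a nonzero multiple of $\omega_i\omega_j$. The locus of $p$-rank at most $f$ is
$t_{11}=\dots=t_{1,g-f}=0$. If $g\ge3$, the locus where the $p$-rank is $0$ and the slopes are not
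$1/g,(g-1)/g$ lies in $t_{22}=0$.
\end{enumerate}

\subsection{Tame covers}\label{Scovers}

The covers given by prime-to-$p$ level structures are tame, since the Jacobian has semistable
reduction along the boundary. Call a connected tame cover $X\to\cH_g$ \emph{large} if it is Galois
and trivializes the $4$-torsion of the Jacobian. Every connected tame cover is dominated by a large one.

A large cover $X$ is a scheme, and it is a tame Galois cover of $M$. Let $G$ be the
quotient of $\Gal(X/\cH_g)$ by the hyperelliptic involution. It acts on $X$, and it
is an extension of $\Sym(n)$ by $\Gal(X/M)$. Let $X^c$ be the normalization of $\cH_g^c$ in $X$.
Automorphisms of a hyperelliptic curve of compact type act faithfully on the $4$-torsion of its
Jacobian, so $X^c$ is also the normalization of $M^c$ in $X$. By Abhyankar's lemma
\cite[\S2.3]{GM71}, if $x\in X^c$ lies over $C$ then, for all sufficiently divisible $m$,
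\begin{equation}\label{Eabh}
\widehat\cO_{X^c,x}=R_C[m]^{I}
\end{equation}
for a subgroup $I$ of $\Gal(R_C[m]/R_C)$. By the going-down theorem, every component of
$(X^c)^{\le f}$ maps onto a component of $(M^c)^{\le f}$. Hence (A) and (B) have
the evident analogues in $X^c$.

\subsection{Coordinates at superspecial points}

The Dieudonn\'e module of a principally polarized superspecial abelian variety has a symplectic
basis with $FX_i=Y_i$ and $FY_i=-pX_i$ \cite[Prop.\ 6.1]{LO98}. By the description of the universal
display \cite[1.12--1.15]{Oor00}, its deformation ring is $k[[\tau_{ij}]]$, where
$\tau=(\tau_{ij})$ is a symmetric matrix and the Hasse--Witt operator is
\[
\varphi_\tau(x)=\tau x^{(p)}.
\]
The $p$-rank of a fiber is the stable rank of $\varphi_\tau$, and its $a$-number is the corank of $\tau$.
At the closed point, the Kodaira--Spencer isomorphism identifies tangent vectors with symmetric
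matrices by means of $d\tau$. For a product, choose the basis factor by factor. The deformations
that preserve the product decomposition are then those for which $\tau$ is block diagonal.

\begin{lemma}\label{Lcoords}
Let $C\in\cH_g^c$ have superspecial Jacobian, and pull $\tau$ back to $R_C$.
\begin{enumerate}
\item[(a)] Suppose $C$ is a tree of elliptic curves, and index the rows of $\tau$ by the vertices.
Then the $\tau_{vv}$, together with the $\tau_{vw}$ for adjacent $v,w$, are coordinates on $R_C$,
and one may take $s_e=\tau_{vw}$ for the edge $e=vw$. In general $\tau_{vw}$ is divisible by the product of
the $s_e$ along the path from $v$ to $w$.
\item[(b)] Suppose $g=3$ and $C$ has an elliptic tail, corresponding to the index $1$. After
possibly exchanging the indices $2$ and $3$, there is a power series $c$ such that
$R_C=k[[\tau_{ij}]]/(\tau_{13}-c\tau_{12})$, and the tail persists exactly along $\tau_{12}=0$.
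If $C$ is a chain with middle component $2$, then $c(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along $s_e=0$ the Jacobian is a product, which gives the divisibility. In genus at most two, the
Torelli map on curves of compact type is an isomorphism of stacks. Restricting to the locus where
all nodes other than $e$ persist therefore gives the rest of (a). It also gives (b) for a chain.

Let $C=E\cup D$ with $D$ smooth and with node $P$. Then $\tau_{11},\tau_{22},\tau_{23},\tau_{33}$ are
coordinates on $\{s=0\}$, and $s$ divides $\tau_{12}$ and $\tau_{13}$. It remains to see that one of the two
quotients is a unit, that is, that the normal derivative of the Torelli map
\[
T_PE\otimes T_PD\longrightarrow H^1(E,\cO)\otimes H^1(D,\cO)
\]
is nonzero. Over $\mathbb C$, it is a universal constant times the tensor product of the differentials of
the two Abel--Jacobi maps \cite{Yam80}, \cite[\S5]{HN20}. Both maps are defined on the moduli space of
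such pairs $(E,D)$ of compact type, which is smooth over $\Z[1/2]$, and the second vanishes nowhere.
So they differ by a rational constant, which is a unit at $p$ by the case of a chain.
\end{proof}

\section{Local structure of the $p$-rank zero stratum}\label{Slocal}

\subsection{Strata of matrices}

Let $\Mat^{\le f}\subset\Mat_g$ be the reduced closed cone of matrices $\tau$ for which $\varphi_\tau$ has
stable rank at most $f$. From now on, $\tau$ is called \emph{nilpotent} if $\varphi_\tau$ is.

\begin{lemma}\label{Lmat}
Let $\tau\in\Mat^{\le g-r}$ have corank one, where $r\ge1$, and let $v$ span its kernel. Then
$\Mat^{\le g-r}$ is smooth of codimension $r$ at $\tau$. Its conormal space is spanned by the functionals
$\delta\mapsto\xi_i\delta v$, where $\xi_1,\dots,\xi_r$ are any row vectors with $\xi_1\ne0$,
$\xi_1\tau=0$ and $\xi_{i+1}\tau=\xi_i^{(p)}$.
\end{lemma}

\begin{proof}
The adjoint operator $\xi\mapsto(\xi\tau)^{(1/p)}$ has one-dimensional kernel, so its nilpotent part is a
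single Jordan block. Thus a sequence $\xi_1,\dots,\xi_r$ as in the statement exists exactly when the stable
rank is at most $g-r$, and it is then linearly independent.

The case $r=1$ concerns the determinant and is clear. Suppose the lemma holds for $r$. Near $\tau$, choose $v$ and
$\xi_1,\dots,\xi_r$ as regular functions on $\Mat^{\le g-r}$. Inside this variety, $\Mat^{\le g-r-1}$ is the
zero set of $\xi_r^{(p)}v$. At a point of this zero set,
\[
d(\xi_r^{(p)}v)=\xi_r^{(p)}\,dv=\xi_{r+1}\tau\,dv=-\xi_{r+1}(d\tau)v.
\]
This functional is independent of the previous ones.
\end{proof}

Call a curve $C\in\cH_g^c$ \emph{transverse} if it has $a$-number $1$ and, for each $f<g$ at least equal to
its $p$-rank, the scheme-theoretic pullback of $\Mat^{\le f}$ under the Hasse--Witt matrix is smooth of
codimension $g-f$ at $C$. This does not depend on the choice of basis, and it is an open condition
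on the non-ordinary locus. We use the same word in genus one, where every supersingular curve is transverse.
The cone $\Mat^{\le0}$ is irreducible, since it is the image of a vector bundle over the flag variety.
It has codimension $g$ by Lemma \ref{Lmat}.

\subsection{Nilpotent matrices supported on a tree}

A \emph{spider} is a tree $\Lambda$ obtained by attaching paths, the \emph{legs}, by one end to a central
vertex $0$. Its \emph{type} is the list of the numbers of vertices in the legs. A \emph{tail} is a terminal
segment of a leg, possibly the whole leg. Suppose $\Lambda$ has $g\ge2$ vertices.
Let $J_\Lambda$ be the space of symmetric matrices whose off-diagonal entries vanish except for the entries $s_e$
corresponding to the edges. Let $N_\Lambda\subset J_\Lambda$ be the cone of nilpotent matrices, and put
\[
N_\Lambda[m]=\{(\tau,(r_e)):\tau\in N_\Lambda,\ r_e^m=s_e\ne0\text{ for all }e\}.
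\]
Let $U_\Lambda\subset N_\Lambda$ be the open set where all $s_e$ are nonzero and the diagonal block of
every tail is invertible.

\begin{lemma}\label{Lcone}
The cone $N_\Lambda$ is pure of dimension $g-1$, and $U_\Lambda$ is dense in it. Each $\tau\in U_\Lambda$
has corank one, its kernel is spanned by a vector with no zero coordinate, and $J_\Lambda$ meets
$\Mat^{\le0}$ transversally at $\tau$.
\end{lemma}

\begin{proof}
Each component of $N_\Lambda$ has dimension at least $(2g-1)-g$. The projection
$(s_e):N_\Lambda\to\mathbb A^{g-1}$ is finite, because $0$ is the only diagonal matrix in the cone.
So each component has dimension $g-1$ and maps onto $\mathbb A^{g-1}$.

Let $T$ be a tail, attached at the vertex $u$. A given component contains a matrix with $s_e\ne0$ exactly for the
edges of the path $T\cup\{u\}$. The block of this path is nilpotent, so it is singular. By the three-term recurrence,
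two consecutive corner minors of a tridiagonal matrix with nonzero off-diagonal entries cannot both vanish.
Hence the block of $T$ is invertible, and $U_\Lambda$ is dense.

Let $\tau\in U_\Lambda$, and suppose $\tau v=0$ and $v_u=0$. Then $v$ vanishes on each tail attached at $u$.
If $u\ne0$, row $u$ shows that $v$ also vanishes at the next vertex toward the center.
Continuing gives $v=0$. This proves the claims about the kernel. Finally, if $v$ spans the kernel and
$\delta\mapsto\xi\delta v$ vanishes on diagonal matrices, then $\xi=0$. So transversality follows from Lemma \ref{Lmat}.
\end{proof}

\begin{proposition}\label{Pspider}
\begin{enumerate}
\item[(a)] If $g\ge4$ and $\Lambda$ has type $(1,1,g-3)$, then $N_\Lambda[m]$ is irreducible for every $m$.
\item[(b)] If $g=3$ and $\Lambda$ has type $(1,1)$, then $N_\Lambda[2]$ is irreducible.
\end{enumerate}
\end{proposition}

\begin{proof}
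Irreducibility is a topological property, so we may work with perfections of varieties and take $p$-th roots
freely. Steps 1 to 3 apply to any spider.

\medskip
{\bf Step 1: a normal form.}
Let $\tau\in U_\Lambda$. The block of each leg defines a bijective $p$-linear operator, which has a basis of fixed
vectors. Use these bases together with the standard basis vector $\be_0$. Then $\varphi=\varphi_\tau$ has the form
\begin{equation}\label{Enormal}
\varphi(x_0,x)=\bigl(tx_0^p+y\cdot x^{(p)},\ x^{(p)}+x_0^pz\bigr),\qquad x,y,z\in k^{g-1},
\end{equation}
and the $g-1$ coordinates are partitioned among the legs. Write $z=\zeta^{(p^{g-1})}$. We claim that an operator
\eqref{Enormal} is nilpotent if and only if the $\zeta_i$ are linearly independent over $\F_p$ and
\begin{equation}\label{Ey}
t=y\cdot z,\qquad y_i=-\prod_{c\in\F_p^{g-1},\ c_i=1}(c\cdot\zeta)^{-1}.
\end{equation}

If $c\cdot z=0$ for some nonzero $c\in\F_p^{g-1}$, then the functional $c\cdot x$ defines a quotient on which
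$\varphi$ is bijective. So assume the $\zeta_i$ are independent. Then $\kappa_1=(1,-z^{(1/p)})$ and
$\kappa_j=(0,z^{(p^{-j})})$, $2\le j\le g$, form a basis. Let $K_j$ be the span of the first $j$ of these vectors,
and let $\pi(x_0,x)=x$. The map $\pi$ is injective on $K_{g-1}$, and $(\pi\varphi)^{-1}(\pi K_{j-1})=K_j$.
By induction $\ker\varphi^j\subset K_j$, and equality holds if $\varphi$ is nilpotent. Hence $\varphi$ is nilpotent
exactly when $\varphi\kappa_1=0$, $\varphi\kappa_2=-\kappa_1$ and $\varphi\kappa_j=\kappa_{j-1}$ for $j\ge3$.
These conditions say that
\[
t=y\cdot z,\qquad y\cdot\zeta^{(p^{g-2})}=-1,\qquad y\cdot\zeta^{(p^j)}=0\quad(0\le j\le g-3).
\]
Cramer's rule and the product formula for Moore determinants give \eqref{Ey}.

\medskip
{\bf Step 2: recovering the matrix.}
Fix a leg with $d$ vertices, and number its basis vectors $\be_1,\dots,\be_d$ and its edge entries
$s_1,\dots,s_d$ outward from the center. In this step, $i$ runs over the coordinates of the leg and $z$ denotes its
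component in the leg. Define
\[
\eta_a(x)=\sum_iy_i^{p^{-a}}x_i,\qquad
D_j=\det\bigl(\eta_a(z^{(p^{b-1})})\bigr)_{1\le a,b\le j}\qquad(1\le j\le d).
\]
Put $\alpha_0=\beta_0=1$, $\alpha_j=s_j\alpha_{j-1}^p$ and $\beta_j=(s_j\beta_{j-1})^{1/p}$. We have $z=s_1\be_1$,
$\eta_1=s_1^{1/p}\be_1^*$ and $\eta_a(x^{(p)})=\eta_{a+1}(x)^p$. Since the block of the leg is tridiagonal, induction gives
\begin{equation}\label{Etri}
z^{(p^{j-1})}\in\alpha_j\be_j+\langle\be_1,\dots,\be_{j-1}\rangle,\qquad
\eta_j\in\beta_j\be_j^*+\langle\be_1^*,\dots,\be_{j-1}^*\rangle.
\end{equation}
Therefore
\begin{equation}\label{ED}
D_j=\alpha_1\beta_1\cdots\alpha_j\beta_j\qquad(1\le j\le d).
\end{equation}

Conversely, suppose that $\zeta$ has independent coordinates, that $t$ and $y$ are given by \eqref{Ey}, and that nonzero
elements $s_j$ satisfy \eqref{ED} for every leg. By triangular factorization of the matrix defining $D_d$, each leg has a
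unique basis satisfying \eqref{Etri}. In this basis the operator $x\mapsto x^{(p)}$ is tridiagonal. Its entries below
the diagonal are $\alpha_j/\alpha_{j-1}^p=s_j$, and those above are $\beta_j^p/\beta_{j-1}=s_j$, for $j\ge2$.
The two entries linking the leg to $\be_0$ equal $s_1$. So we obtain a matrix in $N_\Lambda$.

We now have one function $D_e$ of $\zeta$ for each edge $e$. These functions, and the matrix just constructed, are
unchanged when the $\zeta_i$ are scaled by elements of $\F_p^\times$. In particular each $D_e$ lies in
\[
K_\Lambda=k(\zeta_1^{p-1},\dots,\zeta_{g-1}^{p-1})^{\mathrm{perf}}.
\]
After the substitution $s_e=r_e^m$, the right sides of \eqref{ED} define a map of perfect tori with a triangular matrix
of exponents, whose diagonal entries are $m(1+1/p)$. This map is an abelian \'etale cover of degree $(m(p+1))^{g-1}$.
Pull it back along $(D_e)$ to a dense open set in the space with function field $K_\Lambda$, namely the set
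where the $\zeta_i$ are independent and the $D_e$ are nonzero. By Lemma \ref{Lcone}, the pullback maps onto a dense
subset of $N_\Lambda[m]$. By Kummer theory it is irreducible unless, for some prime $\ell\mid m(p+1)$,
\begin{equation}\label{Erel}
\prod_eD_e^{a_e}\in(K_\Lambda^\times)^\ell\quad\text{with }0\le a_e<\ell\text{ not all zero}.
\end{equation}

\medskip
{\bf Step 3: removing a terminal edge.}
Let $e$ be the last edge of a leg with $d$ vertices, let $i$ be a coordinate of that leg, and let $\Lambda'$ be the
spider obtained by removing $e$. Along $\zeta_i=0$, the function $y_i$ has a simple pole. By \eqref{Ey}, the other $y_j$
are regular there, and they restrict to the corresponding functions for $\Lambda'$ in the variables $\zeta_j^p$; the same
is true of the $z_j$. Each product $y_i^{p^{-a}}z_i^{p^{b-1}}$ with $a,b\ge1$ vanishes along $\zeta_i=0$. Hence every
$D_{e'}$ with $e'\ne e$ restricts to the corresponding function for $\Lambda'$.

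The function $D_e$ is the product of the two $d\times d$ determinants $\det(y_j^{p^{-a}})$ and $\det(z_j^{p^{b-1}})$.
Expand each along the column $j=i$. The relevant cofactors are Moore determinants for $\Lambda'$, and they are nonzero;
the $y_j$ are independent over $\F_p$ because only $y_j$ has a pole along $\zeta_j=0$. So $D_e$ has order
$p^{g-1}-1/p=(p-1)[g]/p$ along $\zeta_i=0$. On $K_\Lambda$, this valuation has value group $(p-1)\Z[1/p]$ and residue field
$K_{\Lambda'}$. We conclude by induction that no $D_e$ vanishes identically, and that a relation \eqref{Erel} has the following
properties.
\begin{enumerate}
\item[(1)] If $a_e\ne0$ for the last edge $e$ of some leg, then $\ell\mid[g]$.
\item[(2)] If $a_e=0$ for such an edge, then \eqref{Erel} holds for $\Lambda'$ with the same exponents.
\end{enumerate}

\medskip
{\bf Step 4: conclusion.}
In case (b), a relation forces $\ell\mid[3]$ by (1). Since $[3]$ is prime to $2(p+1)$, this proves (b).

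In case (a), suppose \eqref{Erel} holds. Let $\zeta_1,\zeta_2$ be the coordinates of the first two legs, with edges
$e_1,e_2$, and let $\zeta_3$ belong to the third leg. Compare orders along the hyperplanes
\[
H=\{\zeta_1+\zeta_2+\zeta_3=0\},\qquad H'=\{\zeta_2+\zeta_3=0\}.
\]
The substitution $\zeta_2\mapsto\zeta_1+\zeta_2$ takes the equation of $H'$ to that of $H$, and it fixes $y_j$ and $z_j$ for
$j\ge3$. So each $D_e$ of the third leg has the same order along $H$ and $H'$. The function $D_{e_2}=y_2^{1/p}z_2$ has
order $-1/p$ along both. The function $D_{e_1}=y_1^{1/p}z_1$ has order $-1/p$ along $H$ and order $0$ along $H'$.
It follows that $a_{e_1}=0$.

Let $\Lambda_0$ be the smallest spider with center $0$ that contains every edge with $a_e\ne0$, and let $h$ be its number
of vertices. Let $\Lambda_1=\Lambda_0\cup e_1$. By (2), the relation holds for both $\Lambda_0$ and $\Lambda_1$. By (1),
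$\ell$ divides both $[h]$ and $[h+1]=1+p[h]$, which is impossible.
\end{proof}

\subsection{Trees of supersingular elliptic curves}

For a curve $C\in\cH_g^c$ of $p$-rank zero, let $Z_C\subset\Spec R_C$ be the $p$-rank zero locus, and let
$Z_C[m]$ be its preimage in $\Spec R_C[m]$.

\begin{proposition}\label{Pgerm}
Let $C$ be a tree of $g\ge2$ supersingular elliptic curves whose dual graph is a spider $\Lambda$.
\begin{enumerate}
\item[(a)] The generic point of each branch of $Z_C$ is transverse.
\item[(b)] If $\Lambda$ has type $(1,1,g-3)$, then $Z_C[m]$ is irreducible for every $m$.
\item[(c)] If $\Lambda$ has type $(1,1)$, then $Z_C[2]$ is irreducible. For every $m$, multiplying both $r_e$ by the same
$m$-th root of unity preserves each branch of $Z_C[m]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Blow up the closed point of $\Spec R_C$. By Lemma \ref{Lcoords}(a), the exceptional divisor is $\PP J_\Lambda$.
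On the chart where it is defined by one of the parameters $u=s_e$, the matrix $\tilde\tau=\tau/u$ is regular, and it
restricts to the tautological matrix on $\PP J_\Lambda$. A branch of $Z_C$ has dimension $g-1$, so its strict transform meets
the exceptional divisor in a subset of $\PP N_\Lambda$ of dimension $g-2$. This subset contains a generic point
$\xi$ of $\PP N_\Lambda$.

By Lemmas \ref{Lmat} and \ref{Lcone}, the pullback of $\Mat^{\le f}$ under $\tilde\tau$ is regular of codimension $g-f$ at
$\xi$ for every $f<g$, and it meets the exceptional divisor transversally. Away from that divisor it equals the pullback
under $\tau$, because $\Mat^{\le f}$ is a cone. This proves (a). It also shows that exactly one branch passes through $\xi$,
and that the local ring $\cO_\xi$ of its strict transform is a discrete valuation ring. Each $s_e$ is a uniformizer of
$\cO_\xi$, and the residue field is $k(\xi)$.

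Suppose $N_\Lambda[m]$ is irreducible. Then so is $\PP N_\Lambda$, and hence so is $Z_C$. If $Z_C[m]$ were reducible, then for some prime
$\ell\mid m$ a monomial $\prod s_e^{a_e}$, with the $a_e$ not all divisible by $\ell$, would be an $\ell$-th power in the function field of
$Z_C$. Its valuation gives $\ell\mid\sum a_e$. Dividing by $u^{\sum a_e}$ and passing to the residue field shows that the monomial is also an
$\ell$-th power on $N_\Lambda$, a contradiction. So the irreducibility statements follow from Proposition \ref{Pspider}.

Finally, the inertia group of $Z_C[m]\to Z_C$ at $\cO_\xi$ is the diagonal subgroup $\mu_m$, since all the $s_e$ are uniformizers.
It preserves one branch, and hence every branch, because the Galois group is abelian.
\end{proof}

\subsection{Singular superspecial curves of genus three}

We also need to treat an elliptic curve attached to a smooth superspecial curve of genus two. Here the tangent cone
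can be reducible, so a different argument is required.

\begin{proposition}\label{Pthree}
If $C\in\cH_3^c$ is singular and superspecial, then $Z_C$ is irreducible.
\end{proposition}

\begin{proof}
Use Lemma \ref{Lcoords}(b), and put $\theta=\tau_{13}-c\tau_{12}$ and $q=p^2$. A nilpotent symmetric $2\times2$ matrix has rank
at most one. So $Z_C\cap\{\tau_{12}=0\}$ is the union of the $p+1$ lines $L$ spanned by the matrices $w_0w_0^T$, where
$w_0=(0,1,y_0)^T$ and $y_0^{p+1}=-1$. Every branch of $Z_C$ has dimension two, so it contains one of these lines.

We first show that
\begin{equation}\label{Ec}
c|_L\text{ is not identically equal to }y_0.
\end{equation}
At a nonzero point of $L$, the tangent vectors to the locus of rank one matrices are $w_0\nu^T+\nu w_0^T$, and $d\theta$ takes the
value $\nu_1(y_0-c)$ on such a vector. So \eqref{Ec} says that the Torelli map is transverse to the locus of $a$-number two
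in $\cA_3$ at the generic point of $L$. The line $L$ is a branch of a complete irreducible family of curves $E\cup D$ of $p$-rank zero,
and the condition depends only on the generic point of this family. Since $\cH_2$ is affine, the family contains a chain of
three elliptic curves. There $c(0)=0\ne y_0$, and \eqref{Ec} follows.

Next we resolve the cone $N$ of all nilpotent symmetric $3\times3$ matrices. For $w$ on the Hermitian curve
$w\cdot w^{(p)}=0$ in $\PP^2$, let $P_w$ be the space of symmetric $\tau$ such that
\[
\tau w^{(p)}=0,\qquad \tau\bigl((w^{(q)})^\perp\bigr)\subset\langle w\rangle.
\]
The second condition says that $\tau$ pairs the planes $w^\perp$ and $(w^{(q)})^\perp$ to zero. Both planes contain $w^{(p)}$, so
this is one linear condition on a symmetric form on $k^3/\langle w^{(p)}\rangle$. The $P_w$ therefore form a vector bundle
$\tilde N$ of rank two over the Hermitian curve. The conditions say that $\varphi_\tau$ lowers the flag
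$\langle w\rangle\subset(w^{(p)})^\perp\subset k^3$, so $P_w\subset N$. A matrix of rank two in $N$ lies in $P_w$, where $w$ spans
$\ker\varphi_\tau$. A matrix of rank one in $N$ has the form $ww^T$ and lies in $P_w$. Thus $\tilde N\to N$ is proper and surjective.
The matrix $w_0w_0^T$ lies only in $P_{w_0}$, since $w_0\cdot w^{(p)}=0$ forces $w=w_0$ on the Hermitian curve.

Let $\tilde Z$ be the preimage of $Z_C$ in the base change of $\tilde N$ to $k[[\tau_{ij}]]$. It is defined by $\theta=0$ and contains the zero section.
Each branch of $Z_C$ is the image of a component of $\tilde Z$. This component contains the lift of some line $L$, and so it passes through the point
$(w_0,0)$. We will show that $\theta$ is irreducible in the completed local ring of $\tilde N$ at each such point. Then only one component of
$\tilde Z$ passes through $(w_0,0)$, and it contains the zero section. It is therefore the same component for all $w_0$, which proves the proposition.

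Near $w_0$, write $w=(x,1,y)^T$. Then $x$ is a local parameter, and both $y-y_0$ and $y^q-y$ vanish to order $p+1$.
The fiber $P_w$ contains $ww^T$ and $w^{(q)}w^{(q)T}$, and the formula
\[
\tau=a\,ww^T+b\,\frac{w^{(q)}w^{(q)T}-ww^T}{x}
\]
trivializes $\tilde N$ near $w_0$. Put $s=\tau_{12}=ax-b(1-x^{q-1})$. Then $x,a,s$ are coordinates, and $L$ is given by $x=s=0$.
Since $\tau_{13}=ys+bx^{q-1}(y^q-y)$, we have
\[
\theta=\gamma s+u\,a\,x^{[3]},\qquad\gamma=y-c-ux^{q+p},
\]
with $u\in k[[x]]^\times$. The series $\gamma(x,0,0)=y-c(0)-ux^{q+p}$ has order $0$ or $p+1$. By \eqref{Ec}, $\gamma\notin(x,s)$, and so
$\theta\notin(x,s)^2$.

Suppose $\theta=\theta_1\theta_2$ with neither factor a unit. We may assume that $\theta_1\in(a,s)$. Comparing coefficients of $s$ modulo $(a,s)^2$ shows that
$\theta_2(x,0,0)$ divides $\gamma(x,0,0)$. So its order $j$ satisfies $1\le j\le p+1<[3]$. Modulo $s$, the factors $\theta_2$ and $\theta_1$ are then
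unit multiples of $x^j$ and $ax^{[3]-j}$. Both lie in $(x,s)$, contradicting $\theta\notin(x,s)^2$.
\end{proof}

\section{Boundary of the $p$-rank zero stratum in a tame cover}\label{Sbound}

In this section $X$ is a large cover with group $G$. Let $\Sk\subset X^c$ be the locus of curves of $p$-rank zero with at least $g-2$ nodes.
Such a curve is either a tree of supersingular elliptic curves, or a tree with one smooth component of genus two and all others elliptic.
In the first case we speak of a \emph{tree point}. The set $\Sk$ is complete and pure of dimension one. Each of its components contains a tree point,
since $\cH_2$ is affine.

\subsection{Genus two}

\begin{lemma}\label{Ltwo}
If $Y$ is a normal irreducible variety, finite and surjective over $M_{0,6}^c$, then $Y^0$ is connected.
\end{lemma}

\begin{proof}
After replacing $Y$ by a finite cover, we may assume that it is finite and surjective over the moduli space of principally polarized abelian
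surfaces with level $4$ structure. Let $Y^*$ be the normalization in $Y$ of the minimal compactification. It is an irreducible projective
threefold on which the Hodge line bundle $\lambda$ is ample. Its non-ordinary locus $Y_1$ is the zero set of the Hasse invariant.
The $p$-rank one locus is a single Ekedahl--Oort stratum. Its generalized Hasse invariant is a section of a power of $\lambda$ on $Y_1$ whose zero set
is exactly the supersingular locus $Y^0$; see \cite[\S\S1.4--1.5]{Box15} or \cite{GK19}.

Recall that a variety is \emph{connected in dimension $d$} if all its components have dimension greater than $d$ and it cannot be disconnected by removing a
closed set of dimension less than $d$. Grothendieck's theorem \cite[XIII, \S2]{SGA2} says that, if a projective variety is connected in dimension
$d\ge1$, then the zero set of a section of an ample line bundle is connected in dimension $d-1$. Apply this twice, starting from $Y^*$ with $d=2$.
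\end{proof}

\subsection{Connectedness}

Let $y\in M^c$ be a tree point and $e$ one of its nodes. Let $W(y,e)\cong M_{0,6}^c$ be the subvariety of $M^c$ obtained by letting the union of the two
components through $e$ vary in genus two, with the other components fixed. By \eqref{Eabh}, the reduced preimage of $W(y,e)$ in $X^c$ is locally a quotient of a
smooth variety, so it is normal. By Lemma \ref{Ltwo}, each of its connected components has a connected $p$-rank zero locus. This locus lies in $\Sk$.

Fix a tree point $y_0$ which is a chain, with the branch points labeled in order along the chain, and fix $x_0\in X^c$ above it. Let $e_1,\dots,e_{g-1}$ be its nodes.
Let $W_j$ be the connected component through $x_0$ of the preimage of $W(y_0,e_j)$.

\begin{lemma}\label{Lbraid}
The group $G$ is generated by elements $\sigma_1,\dots,\sigma_{n-1}$ that satisfy the braid relations, each of which stabilizes some $W_j$.
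If $g=3$, let $T_j\in G$ be the element induced through \eqref{Eabh} at $x_0$ by multiplying $r_{e_j}$ by a primitive $m$-th root of unity,
the same one for $j=1,2$. Then $T_1$ and $T_2$ are conjugate in $G$, and $T_1$ commutes with $\sigma_1$ and $\sigma_2$.
\end{lemma}

\begin{proof}
The pair $(\ov M,\ov M-M)$ is smooth and proper over $\Z$, with relative normal crossings boundary. By the specialization theory of tame covers
\cite[XIII]{SGA1}, we may assume that $k=\ov\F_p$, and $X$ lifts uniquely to a tame cover of $M$ over the Witt ring $W(k)$. The action of $G$ lifts as well.
Let $\ov{\mathcal X}$ be the normalization of $\ov M_{W(k)}$ in this cover. Lift $y_0$ to a section of its boundary stratum. This also lifts the closure of each $W(y_0,e_j)$.

By the relative form of Abhyankar's lemma, $\ov{\mathcal X}$ is locally a quotient of a Kummer cover by a group of order prime to $p$. Hence $\ov{\mathcal X}$, and the reduced preimages in it of
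the lifted section and subvarieties, are proper and flat over $W(k)$ with normal geometric fibers. By Stein factorization, the connected components of their geometric special and generic
fibers correspond, compatibly with the action of $G$. The inertia groups at the lift of $x_0$ also agree in the two fibers. So it suffices to prove the lemma over $\mathbb C$.

There $G$ is a quotient of the mapping class group of a sphere with $n$ marked points, which is generated by the standard half twists $\sigma_i$. Choose the base point near $x_0$. The chain $y_0$ is
obtained by pinching nested circles $\gamma_1,\dots,\gamma_{g-1}$, where $\gamma_j$ encloses the first $2j+1$ points. The support of $\sigma_i$ meets $\gamma_j$ only if $i=2j+1$.
So each $\sigma_i$ is supported in the union of the two pieces adjacent to some $\gamma_j$. A mapping class supported there preserves the connected locus in the augmented Teichm\"uller space where only
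that union varies, and so it stabilizes $W_j$.

Since $s_{e_j}^2$ is a local equation for a boundary divisor of $\ov M$, the elements $T_j$ are the same power of the Dehn twists about the circles $\gamma_j$. If $g=3$, each of $\gamma_1$ and $\gamma_2$ separates
three points from five, so the twists are conjugate. The half twists $\sigma_1$ and $\sigma_2$ are supported away from $\gamma_1$.
\end{proof}

\begin{proposition}\label{Pconn}
The curve $\Sk$ is connected.
\end{proposition}

\begin{proof}
We first show that its image in $X^c/G=M^c/\Sym(n)$ is connected. Each $W(y,e)^0$ is connected. It contains tree points for every partition of the six special points into two triples,
with any two supersingular elliptic curves as components. Suppose the dual graph of $y$ is not a chain. Then a longest path in it has an interior vertex $v$ with an edge $e$ that leaves the path.
In $W(y,e)$, choose a partition that separates the two edges of the path at $v$. The new tree has a longer path. So every tree point is connected to a chain. Changing the components of this chain two at a time
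connects it to $y_0$, up to relabeling.

It follows that $G$ permutes the connected components of $\Sk$ transitively. Each $W_j^0$ is connected and contains $x_0$. So an element that stabilizes $W_j$ also stabilizes the connected component of $\Sk$ through $x_0$.
By Lemma \ref{Lbraid}, such elements generate $G$.
\end{proof}

\subsection{Main intersection result}

\begin{theorem}\label{Tskeleton}
If $g\ge3$, then every irreducible component $S$ of $(X^c)^0$ contains $\Sk$.
\end{theorem}

\begin{proof}
By (B), $S$ meets $\Sk$. By Proposition \ref{Pconn}, it suffices to show that if $x\in S\cap\Sk$, then $S$ contains every branch of $\Sk$ at $x$. Let $C$ be the curve at $x$.
Using \eqref{Eabh}, choose a branch $S'$ of $Z_C[m]$ that maps into $S$. It has dimension $g-1$. Let $B$ be any branch of the preimage of $\Sk$ in $\Spec R_C[m]$. We show that $B\subset S'$.

\medskip
{\bf Case (i): $C$ is not superspecial.}
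Then $C$ has $g-2$ nodes, and its component of genus two has $a$-number one. By (C), $B$ is the only branch of the preimage of $\Sk$. The intersection of $S'$ with the $g-2$ divisors $r_e=0$ has
positive dimension, so it equals $B$.

\medskip
{\bf Case (ii): $C$ is superspecial.}
The generic curve of $B$ has $g-2$ nodes and one component of genus two. Choose one of these nodes, $e_0$, on that component, and let $F$ be the set of the other $g-3$.
Cutting $C$ at the nodes in $F$ leaves a singular superspecial curve $C'$ of genus three, together with supersingular elliptic curves. The latter have no deformations of $p$-rank zero. So, as sets,
\[
Z_C[m]\cap\{r_e=0:e\in F\}=Z_{C'}[m].
\]
The branch $S'$ meets this set in dimension at least two. By Proposition \ref{Pthree}, the intersection maps onto $Z_{C'}$.

The image of $B$ in $Z_{C'}$ is one of the lines $L$ from the proof of that proposition, and $s_{e_0}$ vanishes on it. If $C'$ has a second node, its parameter $\tau_{23}$ is a uniformizer on $L$.
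In either case the preimage of $L$ in $Z_{C'}[m]$ is irreducible, so it equals $B$. The intersection of $S'$ with this preimage maps onto $L$, and therefore $B\subset S'$.
\end{proof}

\section{Monodromy}\label{Smono}

\subsection{Tame monodromy}

\begin{theorem}\label{Ttame}
Suppose $g\ge2$, $0\le f\le g$ and $(g,f)\ne(2,0)$. If $X\to\cH_g$ is a connected tame cover, then $X^f$ is irreducible.
\end{theorem}

\begin{proof}
We may assume that $X$ is large and that $f<g$. By (A), it suffices to prove that $(X^c)^{\le f}$ is irreducible.

\medskip
{\bf Case (i): $f=0$ and $g\ge4$.}
An elliptic curve has four ramification points, so there is a tree point $x$ whose dual graph is the spider of type $(1,1,g-3)$. By Theorem \ref{Tskeleton}, every component of $(X^c)^0$ contains $x$.
By Proposition \ref{Pgerm}(b) and \eqref{Eabh}, $(X^c)^0$ has only one branch at $x$.

\medskip
{\bf Case (ii): $f=0$ and $g=3$.}
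Let $\Omega$ be the set of components of $(X^c)^0$, with its action of $G$. Let $C$ be the chain at $x_0$, and take $m$ even in \eqref{Eabh}. By Theorem \ref{Tskeleton}, every component contains $x_0$.
So $\Omega$ is a quotient of the set of branches of $Z_C[m]$, compatibly with $T_1$ and $T_2$. By Proposition \ref{Pgerm}(c), $T_1T_2$ acts trivially on $\Omega$, and $\langle T_1^2,T_2^2\rangle$ acts transitively.

Hence $T_1$ acts on $\Omega$ as a single cycle, and its centralizer in $\Sym(\Omega)$ is cyclic. By Lemma \ref{Lbraid}, $\sigma_1$ and $\sigma_2$ act through this centralizer, so their actions commute.
The braid relation shows that they are equal. Then $\sigma_3$ commutes with $\sigma_2$ on $\Omega$, and continuing in this way shows that all the $\sigma_i$ act equally. So $G$ acts through an abelian group, and
the conjugate elements $T_1$ and $T_2$ act equally. Now $T_1^2$ and $T_2^2$ both act as $T_1T_2$, that is, trivially. Thus $\Omega$ is a single point.

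\medskip
{\bf Case (iii): $f\ge1$ and $g\ge3$.}
By (B) and the previous cases, every component of $(X^c)^{\le f}$ contains the irreducible variety $X^0$. A general point of $X^0$ is transverse by Proposition \ref{Pgerm}(a), and $X\to\cH_g$ is \'etale.
So $(X^c)^{\le f}$ is smooth at that point, and it has only one component.

\medskip
{\bf Case (iv): $(g,f)=(2,1)$.}
Every component of $(X^c)^{\le1}$ meets $(X^c)^0$ by (B), and $(X^c)^0$ is connected by Lemma \ref{Ltwo}. So it suffices to show that $(X^c)^{\le1}$ has one branch at each point of $(X^c)^0$.
A point of $a$-number one is a smooth curve, and there (C) applies. At a superspecial point, the equation is $\tau_{11}\tau_{22}=\tau_{12}^2$. If the curve is singular, this becomes $\tau_{11}\tau_{22}=r_e^{2m}$ in $R_C[m]$.
Both equations are irreducible.
\end{proof}

\begin{remark}\label{Rsharp}
The hypotheses are necessary. The stratum $\cH_2^0$ is supersingular, so its components have finite $\ell$-adic monodromy, and it becomes reducible in covers of high level.

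Now let $f<g$. Choose a nonzero regular function $h$ on the affine variety $M$ that vanishes on $M^f$. After multiplying by a power of a cross-ratio, we may assume that $h$ has a pole of order prime to $p$
along some boundary divisor. Then $z^p-z=h$ defines a connected \'etale cover of $M$, and hence of $\cH_g$, which splits completely over $M^f$. So the theorem fails for wild covers.
\end{remark}

\subsection{Simultaneous $p$-adic monodromy}

\begin{theorem}\label{Tproduct}
Under the hypotheses of Theorem \ref{Ttame}, let $U\subset\cH_g^f$ be a nonempty open substack. Then
$\pi_1(U)\to\pit(\cH_g)\times\GL_f(\Z_p)$ is surjective.
\end{theorem}

\begin{proof}
The map to the first factor is surjective by Theorem \ref{Ttame}. It remains to show that, if $f\ge1$ and $X$ is large, then every nonempty open subset of $X^f$ has $p$-adic monodromy group $\GL_f(\Z_p)$.

We first show that the ordinary locus of any connected finite \'etale cover $Y\to\cH_f$ has monodromy group $\GL_f(\Z_p)$. Here $\cH_1$ denotes the moduli stack of elliptic curves. We may assume that $Y$ is Galois.
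The ordinary locus of $\cH_f$ has monodromy group $\GL_f(\Z_p)$, by \cite{Igu68} for $f=1$ and by \cite[Prop.\ 5.4]{AP09} for $f\ge2$. So the group for $Y$ is a normal subgroup of $\GL_f(\Z_p)$.

By Proposition \ref{Pgerm}(a) and (A), $Y$ has a transverse point of $p$-rank $f-1$. Choose an arc $\Spec k[[t]]\to Y$ through it, on which the Hasse invariant has a simple zero. Over this arc, the quotient of the connected part of the
$p$-divisible group by its multiplicative part has height two and dimension one, and its Hasse invariant also has a simple zero. By Serre--Tate theory and Igusa's theorem \cite[Thm.\ 4.3]{Kat73}, its generic fiber has monodromy group $\Z_p^\times$.
So the group for $Y$ contains an element that acts by a topological generator $u$ of $\Z_p^\times$ on a direct summand of rank one, and trivially on the quotient. Since $u-1$ is a unit, this element is conjugate to $\diag(u,1,\dots,1)$.
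Its normal closure contains all elementary matrices, so it is $\GL_f(\Z_p)$. This proves the claim, and with it the case $f=g$.

Now let $r=g-f\ge1$. Fix a smooth transverse curve $C_0$ of genus $r$ and $p$-rank zero, with a ramification point. Consider the curves $C_0\cup D$, where $D\in\cH_f$ is attached at one of its ramification points.
Along the boundary divisor containing these curves, the Hasse--Witt matrix is block diagonal. If $D$ is ordinary, Lemma \ref{Lmat} shows that the $r$ local equations for the locus of $p$-rank at most $f$ have independent
differentials on this divisor. So this locus is smooth at $C_0\cup D$ and transverse to the boundary. By \eqref{Eabh}, $(X^c)^f$ is smooth at every point above $C_0\cup D$.

Pull $X^c$ back to the family of curves $C_0\cup D$, and let $Y$ be a connected component of the reduced pullback. By \eqref{Eabh}, $Y$ is finite \'etale over $\cH_f$. Its ordinary locus maps to the smooth locus of the irreducible variety
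$(X^c)^f$, and it has monodromy group $\GL_f(\Z_p)$ by the claim. The fundamental group of that smooth locus is a quotient of the fundamental group of any of its nonempty open subsets. The theorem follows.
\end{proof}

\begin{corollary}\label{Cadelic}
Under the hypotheses of Theorem \ref{Ttame}, every nonempty open substack of $\cH_g^f$ has monodromy group
$\Gamma_2\times\prod_{\ell\ne2,p}\Sp_{2g}(\Z_\ell)\times\GL_f(\Z_p)$ on the product of all the Tate modules.
The geometric generic Jacobian of $\cH_g^f$ has endomorphism ring $\Z$.
\end{corollary}

\begin{proof}
Over $\mathbb C$, the monodromy group of $\cH_g$ is the preimage of $\Sym(2g+2)$ in $\Sp_{2g}(\Z)$ \cite{AC79}. Level covers are tame, so by specialization \cite[XIII]{SGA1} the prime-to-$p$ monodromy group of $\cH_g$ over $k$ is the closure of
this group. By strong approximation, the closure is $\Gamma_2\times\prod_{\ell\ne2,p}\Sp_{2g}(\Z_\ell)$. Now apply Theorem \ref{Tproduct}.

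An endomorphism of the geometric generic Jacobian commutes with an open subgroup of $\Sp_{2g}(\Z_\ell)$. So it acts on the $\ell$-adic Tate module as a scalar, and it is an integer.
\end{proof}

\subsection{Application to Newton polygons}

\begin{corollary}\label{Cnewton}
Suppose $r=g-f\ge3$. The generic curve of $\cH_g^f$ has $a$-number $1$, and its Newton slopes are $0,\ 1/r,\ (r-1)/r,\ 1$, with multiplicities $f,\ r,\ r,\ f$.
\end{corollary}

\begin{proof}
The stratum is irreducible, and by (A) its closure contains the union of a generic curve of $\cH_r^0$ and an ordinary curve of genus $f$. The stated polygon is the lowest one with $p$-rank $f$.
By semicontinuity, we may therefore assume that $f=0$. The $a$-number is $1$ by Proposition \ref{Pgerm}(a).

Use the notation of the proof of Proposition \ref{Pgerm}, for any tree point whose dual graph is a spider. Let $K$ be an algebraic closure of the fraction field of $\cO_\xi$, with an extension of the valuation.
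We obtain a geometric generic curve $C_K$ of $\cH_g^0$. Identify the cotangent space of $\cA_g$ at its Jacobian with $\Sym^2E$, where $E=H^0(C_K,\Omega^1)$. Let $I\subset\Sym^2E$ be the conormal space of the hyperelliptic locus.
In the notation of (C), the conormal space of $\cA_g^0$ is $\omega_1E$, and the two loci meet transversally at $C_K$. If the generic slopes were not $1/g$ and $(g-1)/g$, then $t_{22}$ would vanish on $\cH_g^0$, and so
\begin{equation}\label{Esq}
\omega_2^2\in\omega_1E+I.
\end{equation}

The Hodge bundle over $R_C$ gives a lattice in $E$. Intersect the subspaces in \eqref{Esq} with the induced lattice in $\Sym^2E$, and reduce to the residue field. At the closed point of $\Spec R_C$, the Kodaira--Spencer isomorphism
is given by $d\tau$. So $I$ reduces to the annihilator $J_\Lambda^\perp$. By Lemma \ref{Lmat}, $\omega_1E$ reduces to the space of quadratic forms divisible by $v$, where $v$ spans the kernel of the matrix $\tilde\tau(\xi)$.
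After scaling, $\omega_1$ therefore reduces to $v$. The two reductions meet trivially by Lemma \ref{Lcone}, so the reduction of $\omega_1E+I$ is their sum.

Scaling $\omega_2$ and adding a multiple of $\omega_1$ to it do not affect \eqref{Esq}. So we may assume that $\omega_2$ reduces to a vector $w$ that is not proportional to $v$. Then $w^2-v\nu\in J_\Lambda^\perp$ for some vector $\nu$. This means that
\[
w_i^2=v_i\nu_i\ \text{ for each vertex }i,\qquad 2w_iw_j=v_i\nu_j+v_j\nu_i\ \text{ for each edge }ij.
\]
Multiplying the second equation by $v_iv_j$ gives $(w_iv_j-w_jv_i)^2=0$. No $v_i$ vanishes and $\Lambda$ is connected, so $w$ is proportional to $v$. This is a contradiction.
\end{proof}

\subsection{Further applications}

In this subsection $g\ge2$, $0\le f\le g$ and $(g,f)\ne(2,0)$.

\begin{application}\label{Ahurwitz}
Let $H$ be a finite group of order prime to $p$. In each connected component of the moduli space of \'etale $H$-Galois covers $D\to C$ with $C\in\cH_g$, the locus where $C$ has $p$-rank $f$ is irreducible.
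\end{application}

\begin{proof}
After rigidifying by the center of $H$, each component is a finite \'etale cover of $\cH_g$. In the compactification by twisted covers \cite[\S3]{ACV03}, the local coordinates at the boundary are roots of the smoothing parameters,
of order dividing $|H|$. So the cover is tame, and Theorem \ref{Ttame} applies.
\end{proof}

\begin{application}\label{Afactor}
Let $q$ be a power of $p$, and let $\mu$ be a partition of $2g+2$. Consider the squarefree binary forms $F$ of degree $2g+2$ over $\F_q$ for which $y^2=F$ has $p$-rank $f$. As $q\to\infty$, the proportion of them whose irreducible factors
have degrees $\mu$ is
\[
\frac{\#\{\sigma\in\Sym(2g+2)\text{ of cycle type }\mu\}}{(2g+2)!}+O_{p,g}(q^{-1/2}).
\]
\end{application}

\begin{proof}
Ordering the roots defines a $\Sym(2g+2)$-cover of the variety of such forms. This cover is a bundle over $M^f$ with irreducible fibers. The space of curves with labeled branch points is a tame cover of $\cH_g$, so $M^f$ is geometrically irreducible by
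Theorem \ref{Ttame}. Hence the geometric monodromy group is $\Sym(2g+2)$. Apply the Chebotarev theorem \cite[Thm.\ 9.7.13]{KS99} on a smooth dense open subset.
\end{proof}

\end{document}
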